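\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\J}{\mathfrak{J}}
\newcommand{\I}{\mathfrak{I}}
\newcommand{\E}{\mathfrak{E}}
\newcommand{\D}{\mathfrak{D}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Mat}{\mathsf{M}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Inn}{\overline{\mathrm{Inn}}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\nuc}{\mathrm{nuc}}
\newcommand{\id}{\mathrm{id}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
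\numberwithin{equation}{section}

\begin{document}
\title[The automorphism group of $C^*_r(\F_n)$]{The automorphism group of the reduced $C^{*}$-algebra of a free group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the automorphism group of $\A=C^*_r(\F_n)$, $2\le n<\infty$, modulo approximately inner automorphisms, in terms of the factor $L(\F_n)$. We show that $\Inn(\A)=\Inn_0(\A)$ and that $\Aut(\A)/\Inn(\A)$ is isomorphic, as a topological group, to $(\T^n\rtimes GL_n(\Z))\times\Out(L(\F_n))$. In particular, every automorphism of $L(\F_n)$ preserves $\A$ after an inner perturbation. The proof rests on an approximation property of $\A$: compressions of the identity map by elements of small trace are close to nuclear maps. This property also shows that $\A^{**}$ is the direct sum of $L(\F_n)$ and an injective von Neumann algebra.
\end{abstract}
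\maketitle

\section{Introduction}

For a unital $C^*$-algebra $\A$, give $\Aut(\A)$ the point-norm topology. Let $\Inn(\A)$ be the closure of $\{\Ad(u):u\in U(\A)\}$, and let $\Inn_0(\A)$ be the closure of $\{\Ad(u):u\in U(\A)_0\}$, where $U(\A)_0$ is the identity component of the unitary group. The structure problem for $\Aut(\A)$ is to describe the three layers of the chain
\[
\Inn_0(\A)\lhd\Inn(\A)\lhd\Aut(\A).
\]

Elliott and R{\o}rdam \cite{ER} described them for simple A$\T$ algebras of real rank zero. There the bottom layer is topologically simple, the middle layer is totally disconnected, and the top layer is the automorphism group of ordered $K$-theory with the class of the unit. Ng and Ruiz \cite{NR} extended the first two statements to a large class of simple, nuclear, $\mathcal Z$-stable algebras, and described the top layer by an exact sequence involving $K$-theory, traces and $U(\A)/CU(\A)$. Here $CU(\A)$ is the closed commutator subgroup. Robert \cite{Rob} later proved that $\Inn_0(\A)$ is topologically simple for every simple $\A$. The top layer is now known for all unital, simple, separable, nuclear, $\mathcal Z$-stable algebras satisfying the UCT \cite{CGSTW}.

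These descriptions of the top layer depend on nuclearity and $\mathcal Z$-stability. In this paper we treat $\A=C^*_r(\F_n)$, $2\le n<\infty$, which has neither property. We show that the middle layer is trivial and that there is an exact sequence
\[
\{1\}\to\Inn(\A)\to\Aut(\A)\to\big(\T^n\rtimes GL_n(\Z)\big)\times\Out(L(\F_n))\to\{1\}.
\]
The first factor records the action on $U(\A)/CU(\A)$, as in \cite{NR}. The second records the extension of an automorphism to the free group factor. To our knowledge, neither the kernel nor the range of this map was known. We list some consequences of the theorem and of its proof.
\begin{itemize}
\item[(1)] Every automorphism of $L(\F_n)$ is the product of an inner automorphism and an automorphism of $C^*_r(\F_n)$. Thus any two weakly dense copies of $C^*_r(\F_n)$ in $L(\F_n)$ are unitarily conjugate.
\item[(2)] Every automorphism of $K_1(\A)=\Z^n$ is induced by a unitary of $L(\F_n)$ that normalizes $\A$.
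\item[(3)] Two unital endomorphisms of $\A$ are approximately unitarily equivalent in norm if and only if they are so in the trace norm and they agree on $U(\A)/CU(\A)$.
\item[(4)] Every unitary representation of $\F_n$ that is weakly contained in the regular representation, and disjoint from it, generates an injective von Neumann algebra.
\end{itemize}

We follow the trace-kernel method of Schafhauser \cite{Sch1,Sch2} and of \cite{CGSTW}. Kunnawalkam Elayavalli and Schafhauser \cite{KS} applied this method to ultrapowers of $C^*_r(\F_n)$, using strict comparison \cite{AGKP}. The method classifies nuclear maps, and no endomorphism of $\A$ is nuclear. Our main new point is that the maps $a\mapsto x^*ax$ become nuclear as $\|x\|_2\to0$ (Theorem \ref{t:small}), and that this is all the method needs. The proof uses strong convergence of random unitaries with large matrix coefficients \cite{BC,CGvH}. The idea of combining such convergence with concentration of measure to study $L(\F_n)$ is due to Hayes \cite{Hay}, and a similar counting argument occurs in Pisier's work on quantum expanders \cite{Pis}. The isomorphism problem for reduced free products is studied by Elliott, Li and Niu \cite{ELN}; we do not use their results.

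Section \ref{s:small} proves the approximation property and (4). Section \ref{s:kk} sets up the trace-kernel ideal and classifies the sections of the extensions that arise from it. Section \ref{s:aut} contains the uniqueness and existence theorems for endomorphisms and the structure theorem for $\Aut(\A)$.

\section{Nuclearity of small corners of $C^*_r(\F_n)$}\label{s:small}

The following notation is fixed for the rest of the paper.
\begin{itemize}
\item[(1)] $2\le n<\infty$, $\A=C^*_r(\F_n)$ and $\M=L(\F_n)$. The canonical trace is $\tau$, and $\|x\|_p=\tau(|x|^p)^{1/p}$. The canonical unitaries are $\lambda_g$, those of the free generators are $u_1,\dots,u_n$, and $|g|$ is the word length.
\item[(2)] The symbol $\otimes$ denotes the minimal tensor product, $\precsim$ denotes Cuntz subequivalence, and $\omega$ is a free ultrafilter on $\mathbb N$. We write c.p.\ for completely positive.
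\item[(3)] $S$ always denotes a finite subset of $\F_n$ containing the identity. For a $C^*$-algebra $\D$, the space $\D^S$ carries the maximum norm.
\item[(4)] $\mathcal N_S(\D)\subseteq\D^S$ is the convex cone of tuples $(\eta(\lambda_g))_{g\in S}$, where $\eta:\A\to\D$ is a nuclear c.p.\ map. The distance from $y\in\D^S$ to this cone is $\nu_S(y)$. If $\D$ is a von Neumann algebra, $\bar\nu_S(y)$ is the distance to its weak$^*$ closure.
\item[(5)] For $b\in\D^S$, $\Lambda(b)$ is the largest point in the spectrum of $\re\sum_{g\in S}\lambda_g\otimes b_g^{\op}\in\A\otimes\D^{\op}$.
\end{itemize}
A c.p.\ map $\psi:\A\to\D$ is nuclear if and only if $\nu_S((\psi(\lambda_g))_g)=0$ for every $S$. Note also that the condition $\Lambda(b)\le0$ passes from $(b_g)_g$ to $(x^*b_gx)_g$.

\begin{lemma}\label{l:known}
\begin{enumerate}
\item $\A$ is simple and exact, and $\tau$ is its only tracial state.
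\item $\A$ has stable rank one. Hence it has cancellation of projections, and $U(\A)/U(\A)_0=K_1(\A)$.
\item If $a,b\in\A_+$ and $d_\tau(a)<d_\tau(b)$, then $a\precsim b$. Here $d_\tau(a)=\lim_k\tau(a^{1/k})$.
\item $K_0(\A)=\Z[1]$, the group $K_1(\A)$ is free abelian on $[u_1],\dots,[u_n]$, and $\A$ is $KK$-equivalent to a commutative $C^*$-algebra.
\item The inner automorphisms of $\M$ form a closed subgroup of $\Aut(\M)$ for pointwise $\|\cdot\|_2$-convergence.
\item If $x\in\A$ is supported on words of length $k$, then $\|x\|\le(k+1)\|x\|_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
See, in order, \cite{Pow,BO}, \cite{DHR,Rie}, \cite{AGKP}, \cite{PV,Cun}, \cite{Con} and \cite{Haa}.
\end{proof}

For a tuple $Y=(Y_1,\dots,Y_n)$ of unitaries and $g\in\F_n$, let $Y_g$ be the corresponding word in $Y$.

\begin{lemma}\label{l:rmt}
Let $Y_1,\dots,Y_n$ be independent Haar distributed elements of $U(N)$.
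\begin{enumerate}
\item For $g\neq1$, $\frac1N\Tr(Y_g)\to0$ in probability as $N\to\infty$.
\item There is an absolute constant $c_0>0$ such that $\mathbb P(f\ge\mathbb Ef+s)\le\exp(-c_0Ns^2/L^2)$ for $s>0$, whenever $f:U(N)^n\to\mathbb R$ is $L$-Lipschitz for the $\ell^2$-sum of the unnormalized Hilbert--Schmidt metrics.
\item For every $S$ and $\epsilon>0$, the probability that
\[
\Big\|\sum_{g\in S}Y_g\otimes c_g\Big\|>(1+\epsilon)\Big\|\sum_{g\in S}\lambda_g\otimes c_g\Big\|
\]
tends to $0$ as $N\to\infty$, uniformly over $k\le N$ and $c\in\Mat_k^S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is in \cite{Voi} and part (2) is in \cite{MM}. Part (3) is proved in \cite{BC} and in \cite{CGvH}, for much larger $k$.
\end{proof}

In (3) the coefficients are chosen before $Y$. When $k$ is a small multiple of $N$, the next lemma lets them depend on $Y$.

\begin{lemma}\label{l:matrix}
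For every $S$ and $\epsilon>0$ there are $\delta>0$ and tuples $Y^{(N)}\in U(N)^n$ such that $\frac1N\Tr(Y^{(N)}_g)\to0$ for $g\ne1$, and the following holds for all large $N$. If $1\le k\le\delta N$, $V:\mathbb C^k\to\mathbb C^N$ is an isometry, and $c$ is in the unit ball of $\Mat_k^S$, then
\begin{equation}\label{e:matrix}
\frac1k\re\sum_{g\in S}\Tr(V^*Y^{(N)}_gVc_g)\le\Lambda(c)+4\epsilon .
\end{equation}
\end{lemma}

\begin{proof}
For fixed $k\le N$ and $c$, let $f_c(Y)$ be the maximum over $V$ of the left side of \eqref{e:matrix}. The operator $X\mapsto Y_gXc_g$ on Hilbert--Schmidt matrices is $Y_g\otimes c_g^{\op}$, and $V/\sqrt k$ is a unit vector. Hence
\[
f_c(Y)+|S|\le\Big\||S|+\re\sum_gY_g\otimes c_g^{\op}\Big\|.
\]
The same expression with $\lambda_g$ in place of $Y_g$ has norm $|S|+\Lambda(c)$. Since $|f_c|\le|S|$, Lemma \ref{l:rmt}(3) gives $\mathbb Ef_c\le\Lambda(c)+\epsilon$ for large $N$, uniformly in $k$ and $c$.

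Put $C=1+\sum_{g\in S}|g|$. The Hilbert--Schmidt norm of $Vc_gV^*$ is at most $\sqrt k$, so $f_c$ is $(C/\sqrt k)$-Lipschitz. By Lemma \ref{l:rmt}(2),
\[
\mathbb P\big(f_c\ge\Lambda(c)+2\epsilon\big)\le\exp(-c_0\epsilon^2Nk/C^2).
\]
The unit ball of $\Mat_k^S$ has an $(\epsilon/|S|)$-net with at most $(1+2|S|/\epsilon)^{2|S|k^2}$ points. Both $f_c(Y)$ and $\Lambda(c)$ are $|S|$-Lipschitz in $c$. Choose $\delta\in(0,1)$ with
\[
2|S|\delta\log(1+2|S|/\epsilon)\le c_0\epsilon^2/(2C^2).
\]
Then the probability that \eqref{e:matrix} fails for some $k\le\delta N$, $V$ and $c$ is at most
\[
\sum_{k\ge1}\exp\big(-c_0\epsilon^2Nk/(2C^2)\big),
\]
which tends to $0$. Together with Lemma \ref{l:rmt}(1), this allows us to choose the $Y^{(N)}$.
\end{proof}

\begin{lemma}\label{l:flat}
For every $S$ and $\epsilon>0$ there is $\delta>0$ with the following property. If $p\in\M$ is a projection with $\tau(p)<\delta$, and $b$ is in the unit ball of $(p\M p)^S$ with $\Lambda(b)\le0$, then
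\[
\re\sum_{g\in S}\tau(\lambda_gb_g)\le\epsilon\,\tau(p).
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{l:matrix} with $\epsilon/5$. The tuples $Y^{(N)}$ define a trace-preserving embedding of $\M$ into the tracial ultraproduct $\mathcal Q$ of the algebras $\Mat_N$. We may assume $p\ne0$. Lift $p$ to projections $P_N$ of rank $k_N$, so that $\lim_\omega k_N/N=\tau(p)$. Then $p\mathcal Qp$ is the quotient of $\D=\prod_NP_N\Mat_NP_N$ by an ideal $\D_0$.

Lift $b_g$ to a contraction $\tilde b_g\in\D$, and put $T=\re\sum_g\lambda_g\otimes\tilde b_g^{\op}$. The image of $T_+$ in $\A\otimes(p\mathcal Qp)^{\op}$ is zero. Since $\A$ is exact, $T_+\in\A\otimes\D_0^{\op}$. For a suitable member $e$ of an approximate unit of $\D_0$, the lifts $(1-e)\tilde b_g(1-e)$ therefore satisfy $\Lambda\le\epsilon/5$.

Write the $N$th coordinates of these lifts as $V_Nc^{(N)}_gV_N^*$, where $V_N$ is an isometry with range projection $P_N$. Then $\Lambda(c^{(N)})\le\epsilon/5$, and \eqref{e:matrix} gives
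\[
\re\sum_g\tau(\lambda_gb_g)=\lim_\omega\frac1N\re\sum_g\Tr(V_N^*Y^{(N)}_gV_Nc^{(N)}_g)\le\epsilon\,\tau(p).\qedhere
\]
\end{proof}

To turn this tracial estimate into a norm estimate, we cut a separating functional into pieces of nearly constant density.

\begin{lemma}\label{l:vn}
For every $S$ and $\epsilon>0$ there is $\delta>0$ such that $\bar\nu_S((x^*\lambda_gx)_g)\le\epsilon$ for every contraction $x\in\M$ with $\|x\|_2<\delta$.
\end{lemma}

\begin{proof}
Let $p$ be the spectral projection of $xx^*$ for $(\epsilon^2,1]$. Then $\|x-px\|\le\epsilon$ and $\tau(p)\le\|x\|_2^2/\epsilon^2$. After rescaling $\epsilon$, it is therefore enough to treat $x=p$, a projection of small trace.

Let $F_L(t)=(1-\cos Lt)/(\pi Lt^2)$ be the Fej\'er kernel. Choose $L$ so large that
\[
\kappa:=2\int_{\mathbb R}\min(1,|t|)F_L(t)\,dt\le\frac{\epsilon}{4|S|}.
\]
Let $\delta$ be given by Lemma \ref{l:flat} for $\epsilon'=\epsilon\exp(-L)/4$, and let $\tau(p)<\delta$.

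Suppose that the weak$^*$ closure of $\mathcal N_S(p\M p)$ misses the closed $\epsilon$-ball about $(p\lambda_gp)_g$. This ball is weak$^*$ compact. By the Hahn--Banach theorem there are $h_g\in L^1(p\M p)$ with $\sum_g\|h_g\|_1=1$ such that
\begin{equation}\label{e:sep}
\re\sum_g\tau(h_gz_g)\le0\quad(z\in\mathcal N_S(p\M p)),\qquad
\re\sum_g\tau(\lambda_gh_g)>\epsilon .
\end{equation}
Put $h=\sum_g(|h_g|+|h_g^*|)$. Then $\|h\|_1=2$, and $h_g=h^{1/2}b_gh^{1/2}$ for contractions $b_g$. Compress $h$, $h_g$ and $b_g$ by the spectral projection $f$ of $h$ for $[1/R,R]$. For large $R$ this preserves \eqref{e:sep}. So we may assume that $h$ is an invertible element of $f\M f$, with $f\le p$ and $\|h\|_1\le2$.

For $\zeta_1,\dots,\zeta_m\in\ell^2(\F_n)$ and $x_1,\dots,x_m\in p\M p$, the map $\eta(a)=\sum_{i,j}\langle a\zeta_j,\zeta_i\rangle x_i^*x_j$ is c.p.\ and factors through $\Mat_m$. If $\zeta=\sum_j\zeta_j\otimes x_j\in\ell^2(\F_n)\otimes L^2(p\M p)$, then
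\[
\sum_g\tau(h_g\eta(\lambda_g))=\Big\langle\Big(\sum_g\lambda_g\otimes h_g^{\op}\Big)\zeta,\zeta\Big\rangle .
\]
Such vectors $\zeta$ are dense, so $\Lambda((h_g)_g)\le0$.

For $s\in[0,L)$ and $j\in\Z$, let $f_{j,s}\le f$ be the spectral projection of $\log h$ for $[s+jL,s+(j+1)L)$. Put $\mu=\exp(s+(j+1)L)$. Then $\|f_{j,s}h_gf_{j,s}\|\le\mu$ and $\mu\tau(f_{j,s})\le\exp(L)\tau(hf_{j,s})$. Applying Lemma \ref{l:flat} to each block and summing over $j$ gives
\begin{equation}\label{e:blocks}
\re\sum_g\sum_j\tau(\lambda_gf_{j,s}h_gf_{j,s})\le\epsilon'\exp(L)\|h\|_1\le\epsilon/2.
\end{equation}
We now average over $s$. For $y\in f\M f$,
\[
\Phi(y):=\frac1L\int_0^L\sum_jf_{j,s}yf_{j,s}\,ds=\int_{\mathbb R}F_L(t)\,h^{it}yh^{-it}\,dt.
\]
Indeed, on $L^2(f\M f)$ both sides are the function $(a,b)\mapsto(1-|a-b|/L)_+$ of left and right multiplication by $\log h$.

By H\"older's inequality, the entire function $z\mapsto h^zb_gh^{1-z}$ has $1$-norm at most $\|h\|_1$ on the strip $0\le\re z\le1$. Cauchy's estimate on the middle line gives
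\[
\|h^{it}h_gh^{-it}-h_g\|_1\le2\min(1,|t|)\|h\|_1 .
\]
Hence $\|\Phi(h_g)-h_g\|_1\le2\kappa$. With \eqref{e:blocks}, this yields $\re\sum_g\tau(\lambda_gh_g)\le\epsilon/2+2|S|\kappa\le\epsilon$, contradicting \eqref{e:sep}.
\end{proof}

We recall Popa's dilation of Haagerup's multipliers; see \cite{Haa,Popa}. Let $\widetilde\M=\M*L(\F_n)=L(\F_{2n})$, and write the new generators as $\exp(ia_1),\dots,\exp(ia_n)$ with $-\pi\le a_j\le\pi$. Let $P_\M$ be the trace-preserving expectation onto $\M$. For $0<t<1$ there is an automorphism $\alpha_t$ of $\widetilde\M$ that fixes each $a_j$ and sends $u_j$ to $\exp(ita_j)u_j$. With $r=\sin(\pi t)/(\pi t)$, freeness shows that the normal, unital, c.p.\ map
\[
m_r=P_\M\circ\alpha_t|_\M\qquad\text{satisfies}\qquad m_r(\lambda_g)=r^{|g|}\lambda_g .
\]
As $r\to1$, we have $m_r(x)\to x$ in $\|\cdot\|_2$ for $x\in\M$, and in norm for $x\in\A$.

\begin{lemma}\label{l:mr}
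For $0<r<1$ we have $m_r(\M)\subseteq\A$. For $y\in\A^S$, the distance $\nu_S(y)$ computed in $\A$ equals the distance $\bar\nu_S(y)$ computed in $\M$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:known}(6), $m_r(x)$ is a norm convergent sum of homogeneous terms in $\A$, and $\|m_r(x)\|\le\sum_k(k+1)r^k\|x\|_2$. So $m_r:\M\to\A$ is weak$^*$-to-weak continuous. It therefore carries the weak$^*$ closure of $\mathcal N_S(\M)$ into the weak closure of $\mathcal N_S(\A)$, which is the norm closure by convexity. For $z$ in the former set,
\[
\nu_S(y)\le\|y-m_r(z)\|\le\|y-m_r(y)\|+\|y-z\|.
\]
Letting $r\to1$ gives $\nu_S(y)\le\bar\nu_S(y)$. The reverse inequality is clear.
\end{proof}

\begin{theorem}\label{t:small}
For every $S$ and $\epsilon>0$ there is $\delta>0$ such that the following estimates hold in $\A$ for every contraction $x\in\A$ with $\|x\|_2<\delta$:
\begin{enumerate}
\item[(a)] $\nu_S((x^*\lambda_gx)_g)\le\epsilon$;
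\item[(b)] $\nu_S((x^*m_r(\theta(\lambda_g))x)_g)\le\epsilon$ for all $\theta\in\Aut(\M)$ and all $0<r<1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\delta$ be given by Lemma \ref{l:vn} for the group $\F_{2n}$ and the set $S\subseteq\F_n\subseteq\F_{2n}$. Put $\tilde\theta=\alpha_t\circ(\theta*\id)\in\Aut(\widetilde\M)$ and $y=\tilde\theta^{-1}(x)$. Then $\|y\|_2<\delta$ and
\[
x^*m_r(\theta(\lambda_g))x=P_\M\big(\tilde\theta(y^*\lambda_gy)\big).
\]
Nuclear maps on $C^*_r(\F_{2n})$ restrict to nuclear maps on $\A$, and $P_\M\circ\tilde\theta$ is normal, unital and c.p. So $\bar\nu_S\le\epsilon$ for this tuple, and (b) follows from Lemma \ref{l:mr}. For (a), take $\theta=\id$ and let $r\to1$.
\end{proof}

\begin{corollary}\label{c:bidual}
If $\pi$ is a unital representation of $\A$ disjoint from the regular representation, then $\pi(\A)''$ is injective. Thus $\A^{**}$ is the direct sum of $\M$ and an injective von Neumann algebra.
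\end{corollary}

\begin{proof}
By disjointness and Kaplansky's theorem, there is a net of positive contractions $x_i\in\A$ with $\|x_i\|_2\to0$ and $\pi(x_i)\to1$ strongly. By Theorem \ref{t:small}(a), $\pi$ is a point-ultraweak limit of nuclear c.p.\ contractions into $\pi(\A)''$. Hence multiplication of $\pi(\A)$ with $\pi(\A)'$ is continuous on $\A\otimes\pi(\A)'$ \cite[Theorem 3.8.5]{BO}. By \cite[Proposition 3.6.5]{BO}, there is a conditional expectation from $B(H_\pi)$ onto $\pi(\A)'$. So $\pi(\A)'$ is injective, and therefore so is $\pi(\A)''$.
\end{proof}

\section{The trace-kernel ideal and sections of extensions}\label{s:kk}

\subsection{The determinant}
Extend $\tau$ to matrix algebras over $\A$ without normalization. Since $\tau(K_0(\A))=\Z$, the determinant of de la Harpe and Skandalis \cite{HS} is a continuous homomorphism from the identity component of $\bigcup_mU(\Mat_m(\A))$ to $\T$. It sends $\exp(ih)$ to $\exp(i\tau(h))$. It is trivial on every commutator of unitaries, because such a commutator is stably a commutator within the identity component. By Lemma \ref{l:known}(4), it extends uniquely to a homomorphism $\det$ on the whole group with $\det(u_i)=1$ for all $i$. Put
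\[
d:U(\A)\to\T\times\Z^n,\qquad d(u)=(\det u,[u]).
\]
This continuous surjection identifies $U(\A)/CU(\A)$ with $\T\times\Z^n$ \cite{Tho}.

A unital endomorphism $\beta$ of $\A$ preserves $\tau$. It therefore extends to a normal endomorphism $\bar\beta$ of $\M$. It also induces an endomorphism $\gamma_\beta$ of $\T\times\Z^n$ with $d\circ\beta=\gamma_\beta\circ d$. The map $\gamma_\beta$ fixes $\T$ pointwise and is determined by the elements $d(\beta(u_i))$. The automorphisms of $\T\times\Z^n$ that fix $\T$ pointwise form the group
\[
G_n=\mathrm{Hom}(\Z^n,\T)\rtimes GL_n(\Z)\cong\T^n\rtimes GL_n(\Z).
\]

\subsection{The trace-kernel ideal}
Let $\A_\omega$ be the norm ultrapower of $\A$, and let $\J$ be the ideal of elements $(x_k)$ with $\lim_\omega\|x_k\|_2=0$. By Kaplansky's theorem there is an extension
\[
0\to\J\to\A_\omega\xrightarrow{q}\M^\omega\to0,
\]
where the tracial ultrapower $\M^\omega$ is a $\mathrm{II}_1$ factor. Unitaries of $\M^\omega$ are exponentials, so they lift to unitaries of $\A_\omega$. For a unitary $w$ over $\A_\omega$, represented by unitaries $w_k$, put $\det_\omega(w)=\lim_\omega\det(w_k)$.

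\begin{lemma}\label{l:J}
\begin{enumerate}
\item $K_0(\J)=0$.
\item Let $w\in1+\J$ be a unitary with $[w]=0$ in $K_1(\A_\omega)$ and $\det_\omega(w)=1$. Then $[w]=0$ in $K_1(\J)$.
\item If $b\in\J_+$ and $c\in(\A_\omega)_+\setminus\J$, then $b\precsim c$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $K_1(\M^\omega)=0$, and the trace identifies $K_0(\M^\omega)$ with $\mathbb R$. So $K_0(\J)$ is the kernel of the trace on $K_0(\A_\omega)$. Projections over $\A$ have integer trace, and two with the same trace are equivalent by Lemma \ref{l:known}(2) and (4). Hence projections over $\A_\omega$ with the same trace are equivalent.

(2) The class $[w]$ lies in the image of the exponential map $K_0(\M^\omega)\to K_1(\J)$, which kills $[1]$. So $[w]=[\exp(2\pi ic)]$ for a self-adjoint lift $c$ of a projection of trace $s\in[0,1)$. The map $\det_\omega$ is trivial on exponentials of self-adjoint matrices over $\J$, so it factors through $K_1(\J)$. Thus $\exp(2\pi is)=1$. It follows that $s=0$, $c\in\J$ and $[w]=0$.

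(3) Choose positive representing sequences, and $t>0$ with $(c-t)_+\notin\J$. Let $\epsilon>0$. Along $\omega$, we have $d_\tau((b_k-\epsilon)_+)\to0$, while $d_\tau((c_k-t)_+)$ is bounded away from $0$. By Lemma \ref{l:known}(3), for $\omega$-most $k$ there is $x_k$ with $x_k^*x_k=(b_k-2\epsilon)_+$ and with $x_kx_k^*$ in the hereditary subalgebra of $(c_k-t)_+$. For $x=(x_k)$ and $f(s)=\min(1,s/t)$, we get $(b-2\epsilon)_+=x^*f(c)x\precsim c$.
\end{proof}

\subsection{Tame maps}

\begin{definition}
A c.p.\ map $\sigma:\A\to\A_\omega$ is \emph{tame} if $a\mapsto x^*\sigma(a)x$ is nuclear for every $x\in\J$.
\end{definition}

\begin{lemma}\label{l:tame}
Let $\sigma:\A\to\A_\omega$ be c.p., and let $(s_k(g))_k$ represent $\sigma(\lambda_g)$. Then $\sigma$ is tame if and only if for every $S$ and $\epsilon>0$ there is $\delta>0$ such that, for $\omega$-most $k$,
\begin{equation}\label{e:tame}
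\nu_S((x^*s_k(g)x)_g)\le\epsilon\quad\text{for all contract ions }x\in\A\text{ with }\|x\|_2<\delta .
\end{equation}
In particular, every unital endomorphism of $\A$ is tame as a map into $\A_\omega$. For $\theta\in\Aut(\M)$, there is a tame, unital, c.p.\ map $\sigma:\A\to\A_\omega$ with $q\circ\sigma=\theta|_\A$.
\end{lemma}

\begin{proof}
We first check that $\nu_S(y)=\lim_\omega\nu_S(y_k)$ for $y=(y_k)\in\A_\omega^S$. The inequality $\ge$ holds because c.p.\ maps from matrix algebras into $\A_\omega$ have bounded c.p.\ lifts. For $\le$, approximate $y_k$ using a c.p.\ map $\eta_k:\A\to\A$ that factors through a matrix algebra. These maps are uniformly bounded, since $S$ contains the identity. By Arveson's theorem, $(\eta_k):\A\to\A_\omega$ extends to a c.p.\ map on $B(\ell^2(\F_n))$. It is therefore nuclear, because $\A$ is exact.

This formula shows that the stated condition implies tameness. Suppose the condition fails for $S$ and $\epsilon$. Let $X_j$ be the set of $k\ge j$ for which \eqref{e:tame} fails with $\delta=1/j$. These sets decrease, belong to $\omega$, and have empty intersection. For $k\in X_j\setminus X_{j+1}$, choose $x_k$ witnessing the failure. Then $x=(x_k)\in\J$ and $\nu_S((x^*\sigma(\lambda_g)x)_g)\ge\epsilon$, so $\sigma$ is not tame.

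By Theorem \ref{t:small}(a), the inclusion $\iota:\A\to\A_\omega$ is tame. Hence so is $\iota\circ\beta$ for each endomorphism $\beta$. For the last statement, take $\sigma(a)=(m_{r_k}(\theta(a)))_k$ with $r_k\to1$, and use Theorem \ref{t:small}(b).
\end{proof}

Let $H$ be a countably generated Hilbert module over a separable $C^*$-algebra $\I$. A c.p.\ map $\rho:\A\to\mathcal L(H)$ is \emph{weakly nuclear} if $x^*\rho(\cdot)x:\A\to\K(H)$ is nuclear for all $x\in\K(H)$. This property passes to countable direct sums. It holds for $\lambda\otimes1$ on $\ell^2(\F_n)\otimes\I$. A c.p.\ section of an extension by $\I$ is called weakly nuclear if it is so as a map into the multiplier algebra $\mathcal L(\I)$.

\begin{definition}
A unital extension $0\to\I\to\E\xrightarrow{q}\A\to0$ is \emph{admissible} if $\I$ is separable and nonzero, $K_0(\I)=0$, and $b\precsim c$ in $\E$ for all $b\in\I_+$ and $c\in\E_+\setminus\I$.
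\end{definition}

\begin{lemma}\label{l:sep}
Let $\sigma_1,\sigma_2:\A\to\A_\omega$ be tame, unital, c.p.\ maps such that $q\circ\sigma_1=q\circ\sigma_2$ is a $*$-homomorphism. Let $X\subseteq\J$ be countable. Then there is a $C^*$-subalgebra $\I\subseteq\J$ containing $X$ such that
\begin{enumerate}
\item $\E=\sigma_1(\A)+\I=\sigma_2(\A)+\I$ is an admissible extension of $\A$ by $\I$, with weakly nuclear sections $\sigma_1$ and $\sigma_2$;
\item $K_1(\I)\to K_1(\J)$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct separable unital subalgebras $\D_1\subseteq\D_2\subseteq\cdots$ of $\A_\omega$, and write $\I_j=\D_j\cap\J$. Let $\D_1$ contain $X$, a nonzero element of $\J$, and the ranges of $\sigma_1$ and $\sigma_2$. Given $\D_j$, choose $\D_{j+1}$ so large that the following hold.
\begin{itemize}
\item[(i)] The kernel of $K_*(\I_j)\to K_*(\J)$ vanishes in $K_*(\I_{j+1})$.
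\item[(ii)] For $x$ in a countable dense subset of $\I_j$, the maps $x^*\sigma_i(\cdot)x$ are nuclear as maps into $\I_{j+1}$.
\item[(iii)] For $b$ and $c$ in countable dense subsets of $(\I_j)_+$ and $(\D_j)_+$, and rational $t>0$ with $(c-t)_+\notin\J$, we have $b\precsim(c-t)_+$ in $\D_{j+1}$.
\end{itemize}
Each condition requires only countably many new elements. For (ii), a nuclear map into $\A_\omega$ with range in $\J$ is nuclear into $\J$, by cutting with an approximate unit. For (iii), use Lemma \ref{l:J}(3).

Let $\D$ be the closure of $\bigcup_j\D_j$. Then $\I=\D\cap\J$ is the closure of $\bigcup_j\I_j$. By (i) and Lemma \ref{l:J}(1), $K_0(\I)=0$ and (2) holds. The algebra $\E$ is the preimage in $\D$ of $q(\sigma_1(\A))\cong\A$, and (ii) gives weak nuclearity.

If $c\in\E_+\setminus\I$, there are $c'$ and $t$ as in (iii) with $\|c-c'\|<t$, so $(c'-t)_+\precsim c$. By (iii), $b\precsim c$ in $\D$ for all $b\in\I_+$. Multiplying the elements that witness this by an approximate unit of $\I$, we may take them in $\I$.
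\end{proof}

\subsection{Nuclear $KK$-theory}\label{ss:facts}
Let $\I$ be separable and stable. A \emph{Cuntz pair} is a pair of representations on a Hilbert $\I$-module that agree modulo compact operators. We use the following results; see also \cite{Sch1} and \cite[Section 2]{Sch2}.

\begin{itemize}
\item[(K1)] By Lemma \ref{l:known}(4), Skandalis' theorem \cite{Ska} and the UCT \cite{RS},
\[
KK^j_{\nuc}(\A,\I)\cong KK^j(\A,\I)\cong\mathrm{Hom}(K_*(\A),K_{*+j}(\I)).
\]
For $j=0$, the classes are represented by weakly nuclear Cuntz pairs. A unital pair $(\rho_+,\rho_-)$ sends $[1]$ to $0$ and $[u_i]$ to $[\rho_+(u_i)\rho_-(u_i)^*]$. For $j=1$, an extension with a weakly nuclear contractive c.p.\ section has a class, given by its boundary maps. This class is zero if and only if the sum of the extension with some weakly nuclear representation has a weakly nuclear multiplicative section.

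\item[(K2)] (Dadarlat--Eilers \cite{DE}.) Let $(\phi,\psi)$ be a weakly nuclear Cuntz pair of representations of a separable $C^*$-algebra, with class zero in $KK_{\nuc}$. Then there are a weakly nuclear representation $\eta$ and unitaries $v_j\in1+\K$ with $\Ad(v_j)\circ(\phi\oplus\eta)\to\psi\oplus\eta$ in the point-norm topology.

\item[(K3)] (Elliott--Kucerovsky \cite{EK}.) Let $0\to\I\to\E\to\A\to0$ be a unital extension that is \emph{purely large}: for each $c\in\E\setminus\I$, the algebra $\overline{c\I c^*}$ contains a stable subalgebra that is full in $\I$. Then the extension is unitarily equivalent, by a multiplier unitary, to its sum with any unital weakly nuclear representation.
\end{itemize}

\begin{remark}\label{r:unital}
When $K_0(\I)=0$, we can pass to unital maps as follows. Let $\rho$ be a weakly nuclear representation. Let $\rho'$ be a weakly nuclear c.p.\ map that agrees with $\rho$ modulo compact operators, with $\rho'(1)$ a projection. Apply (K2) to the algebra $\mathbb C$. This gives a projection $Q$ such that $\rho(1)\oplus Q$ and $\rho'(1)\oplus Q$ are conjugate by a unitary in $1+\K$. By Kasparov's stabilization theorem, we may enlarge $Q$ so that it is the unit of a copy of $\lambda\otimes1$. Add this representation to both maps, conjugate the first, and cut down to the common unit. Both maps are now unital. For a Cuntz pair, the induced homomorphism on $K_1(\A)$ is unchanged.
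\end{remark}

\subsection{Some technical results}

\begin{lemma}\label{l:absorb}
Let $0\to\I\to\E\xrightarrow{q}\A\to0$ be admissible. Then $\I$ is stable and essential in $\E$. If $\eta$ is a unital weakly nuclear representation of $\A$ on a module $H\cong\I$, then there are unitaries $U_k:\I\to\I\oplus H$ such that, for every $e\in\E$, the operator
\[
U_keU_k^*-e\oplus\eta(q(e))
\]
is compact and tends to $0$ in norm.
\end{lemma}

\begin{proof}
Let $c\in\E_+\setminus\I$. By admissibility, the ideal generated by $c$ contains $\I$. So $\I$ is essential, and $\I_c=\overline{c\I c}$ is full in $\I$.

Let $a\in(\I_c)_+$ and $\epsilon>0$. Choose a continuous $f\ge0$ with $f(0)=1$ and $f=0$ on $[\epsilon,\infty)$. Then $c'=f(a)cf(a)$ lies in $\overline{c\E c}\setminus\I$ and is orthogonal to $(a-\epsilon)_+$. As $(a-\epsilon)_+\precsim c'$, there is $x$ with $x^*x=(a-2\epsilon)_+$ and $xx^*\in\overline{c'\E c'}$. Then $x\in\I_c$ and $x^2=0$. By the criterion of Hjelmborg and R{\o}rdam \cite{HR}, $\I_c$ is stable. Hence the extension is purely large. Taking $c=1$ shows that $\I$ is stable.

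Apply (K3) to the infinite repeat $\eta^\infty$. We get a unitary $U:\I\to\I\oplus H^\infty$ such that
\[
R(e)=UeU^*-e\oplus\eta^\infty(q(e))
\]
is compact for all $e\in\E$. Let $T_k:\I\oplus H^\infty\to(\I\oplus H^\infty)\oplus H$ be the unitary that moves the $k$th copy of $H$ to the last summand and shifts the later copies down by one. Then $T_k\xi\to(\xi,0)$ for every $\xi$. Hence $T_kRT_k^*\to R\oplus0$ in norm for every compact $R$. For $U_k=(U^*\oplus1)T_kU$, we have
\[
U_keU_k^*-e\oplus\eta(q(e))=(U^*\oplus1)\big(T_kR(e)T_k^*-R(e)\oplus0\big)(U\oplus1).\qedhere
\]
\end{proof}

Part (b) of the next theorem is a unital form of the $KK$-uniqueness theorem, which Szab\'o \cite{Sza} proved in much greater generality. We include the short deduction from (K2). Part (c) uses the Fredholm module on the Cayley tree from \cite{PV}.

\begin{theorem}\label{t:sections}
Let $0\to\I\to\E\xrightarrow{q}\A\to0$ be admissible.
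\begin{enumerate}
\item[(a)] Suppose that there is a weakly nuclear, unital, c.p.\ section $\sigma$, and that unitaries $w_1,\dots,w_n\in\E$ lift $u_1,\dots,u_n$. Then there is a weakly nuclear, unital, multiplicative section $\phi$ with $[\phi(u_i)w_i^*]=0$ in $K_1(\I)$ for all $i$.
\item[(b)] Let $\phi$ and $\psi$ be weakly nuclear, unital, multiplicative sections with $[\phi(u_i)\psi(u_i)^*]=0$ in $K_1(\I)$ for all $i$. Then $\phi$ and $\psi$ are approximately unitarily equivalent by unitaries in $1+\I$.
\item[(c)] Let $\phi$ be a unital multiplicative section, $v\in1+\I$ a unitary, and $\epsilon>0$. Then there is a unitary $w\in1+\I$ with $[w]=[v]$ in $K_1(\I)$ and $\|w\phi(u_i)-\phi(u_i)w\|<\epsilon$ for all $i$.
\end{enumerate}
\end{theorem}

\begin{proof}
We regard $\E$ as a subalgebra of $\mathcal L(\I)$. Before applying Lemma \ref{l:absorb}, we add a copy of $\lambda\otimes1$ where necessary, so that the module is isomorphic to $\I$.

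(a) The generators of $K_*(\A)$ lift to $\E$, so the boundary maps vanish. By (K1) and Remark \ref{r:unital}, there are unital weakly nuclear representations $\eta$ and $\rho$ such that $\rho$ agrees with $\sigma\oplus\eta$ modulo compact operators. Take $U_k$ for $\eta$ as in Lemma \ref{l:absorb}. Then $\phi_0=U_1^*\rho(\cdot)U_1$ agrees with $\sigma$ modulo $\I$. So $\phi_0$ is a weakly nuclear, unital, multiplicative section.

By (K1) and Remark \ref{r:unital} again, there is a unital weakly nuclear Cuntz pair $(\rho_+,\rho_-)$ with
\[
[\rho_+(u_i)\rho_-(u_i)^*]=[w_i\phi_0(u_i)^*]\qquad(1\le i\le n).
\]
Now take $U_k$ for $\rho_-$, and put $\phi=U_k^*(\phi_0\oplus\rho_+)(\cdot)U_k$. This is again a weakly nuclear, unital, multiplicative section. For large $k$, the unitary $\phi(u_i)\phi_0(u_i)^*$ is close to $U_k^*(1\oplus\rho_+(u_i)\rho_-(u_i)^*)U_k$, and both lie in $1+\I$. So $[\phi(u_i)\phi_0(u_i)^*]=[w_i\phi_0(u_i)^*]$, as required.

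(b) By (K1), the Cuntz pair $(\phi,\psi)$ has class zero. Take $\eta$ and $v_j$ as in (K2). The $v_j$ asymptotically commute with $1\oplus\eta(1)$. Compressing to this projection and taking polar parts, we may assume that $\eta$ is unital. The unitaries $U_k$ of Lemma \ref{l:absorb} satisfy both
\[
\Ad(U_k)\circ\phi\to\phi\oplus\eta\qquad\text{and}\qquad\Ad(U_k)\circ\psi\to\psi\oplus\eta .
\]
So the unitaries $U_k^*v_jU_k\in1+\I$, for large $j$ and $k$, approximately conjugate $\phi$ to $\psi$.

(c) Let $H_0$ be the Hilbert space with orthonormal basis the vertices and edges of the Cayley tree of $\F_n$. The translation representation $\pi$ on $H_0$ is a multiple of the regular representation. For $g\ne1$, let $e(g)$ be the edge at $g$ that points toward $1$. The map $g\mapsto e(g)$ is a bijection onto the set of edges. Fix $R\in\mathbb N$, and define an isometry $Z:\ell^2(\F_n)\to H_0$ by $Z\delta_1=\delta_1$ and
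\[
Z\delta_g=\cos(t_g)\,\delta_g+\sin(t_g)\,\delta_{e(g)},\qquad t_g=\tfrac\pi2\min(1,|g|/R).
\]
For a generator $s$, we have $e(sg)=se(g)$ unless $g\in\{1,s^{-1}\}$. Hence $\|Zu_i-\pi(u_i)Z\|=O(1/R)$. So $P=ZZ^*$ commutes with each $\pi(u_i)$ up to $O(1/R)$. The projection $Q$ onto the span of the edges commutes with $\pi$ exactly.

The projections $P$ and $Q$ agree on the orthogonal complement of the finite-dimensional space spanned by the ball of radius $R$. On that space their ranks are the numbers of vertices and of edges in the ball, which differ by one. Therefore
\[
W=\big(1+P\otimes(v-1)\big)\big(1+Q\otimes(v^*-1)\big)
\]
is a unitary in $1+\K(H_0)\otimes\I$ with $[W]=[v]$. It commutes with $\pi(u_i)\otimes1$ up to $O(1/R)$. Take $U_k$ for the weakly nuclear representation $\pi\otimes1$, and put $w=U_k^*(1\oplus W)U_k$ with $R$ and $k$ large.
\end{proof}

\section{The automorphism group of $C^*_r(\F_n)$}\label{s:aut}

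\subsection{Uniqueness and existence of endomorphisms}

\begin{lemma}\label{l:unique}
Let $\phi,\psi:\A\to\A_\omega$ be tame unital $*$-homomorphisms with $q\circ\phi=q\circ\psi$. Suppose that $[\phi(u_i)]=[\psi(u_i)]$ in $K_1(\A_\omega)$ and $\det_\omega\phi(u_i)=\det_\omega\psi(u_i)$ for all $i$. Then $\phi$ and $\psi$ are approximately unitarily equivalent.
\end{lemma}

\begin{proof}
By Lemma \ref{l:J}(2), $[\phi(u_i)\psi(u_i)^*]=0$ in $K_1(\J)$. Apply Lemma \ref{l:sep} to $\phi$ and $\psi$, and then Theorem \ref{t:sections}(b).
\end{proof}

For normal unital endomorphisms $\theta$ and $\theta'$ of $\M$, write $\theta\approx_2\theta'$ if $\Ad(v_k)\circ\theta\to\theta'$ pointwise in $\|\cdot\|_2$ for some unitaries $v_k\in\M$. This is an equivalence relation compatible with composition.

\begin{theorem}\label{t:unique}
Two unital endomorphisms $\beta$ and $\beta'$ of $\A$ are approximately unitarily equivalent if and only if $\gamma_\beta=\gamma_{\beta'}$ and $\bar\beta\approx_2\bar\beta'$.
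\end{theorem}

\begin{proof}
The conditions are necessary, because $d$ is continuous and invariant under conjugation. Conversely, $\bar\beta\approx_2\bar\beta'$ gives a unitary of $\M^\omega$ that conjugates $\beta$ to $\beta'$. Lift it to a unitary $v\in\A_\omega$. The maps $\Ad(v)\circ\beta$ and $\beta'$ into $\A_\omega$ are tame by Lemma \ref{l:tame}, and they agree modulo $\J$. Since $\gamma_\beta=\gamma_{\beta'}$, they satisfy the other hypotheses of Lemma \ref{l:unique}. So $\beta$ and $\beta'$ are approximately unitarily equivalent in $\A_\omega$, and hence in $\A$.
\end{proof}

\begin{theorem}\label{t:exist}
For every $\gamma\in G_n$ and $\theta\in\Aut(\M)$ there is a unital endomorphism $\beta$ of $\A$ with $\gamma_\beta=\gamma$ and $\bar\beta\approx_2\theta$.
\end{theorem}

\begin{proof}
Choose $y_i\in U(\A)$ with $d(y_i)=\gamma(d(u_i))$. Write $\theta(u_i)y_i^*=\exp(2\pi ia_i)$ with $a_i\in\M$ self-adjoint. The element $a_i$ lies in a diffuse abelian subalgebra of $\M$. Adding a projection from that subalgebra, we may assume that $\tau(a_i)\in\Z$. Lift $a_i$ to a self-adjoint $\tilde a_i\in\A_\omega$, and put $w_i=\exp(2\pi i\tilde a_i)y_i$. Then
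\[
q(w_i)=\theta(u_i),\qquad[w_i]=[y_i]\text{ in }K_1(\A_\omega),\qquad\det\nolimits_\omega w_i=\det y_i .
\]

Let $\sigma$ be the tame lift of $\theta|_\A$ from Lemma \ref{l:tame}. Apply Lemma \ref{l:sep} with $\sigma_1=\sigma_2=\sigma$ and $X=\{w_i-\sigma(u_i)\}$, and then apply Theorem \ref{t:sections}(a). We obtain a unital $*$-homomorphism $\phi:\A\to\E\subseteq\A_\omega$. It is weakly nuclear relative to $\I$, it agrees with $\sigma$ modulo $\I$, and $[\phi(u_i)w_i^*]=0$ in $K_1(\I)$.

We claim that $\phi$ is tame. Let $(e_j)$ be an approximate unit of $\I$ that is quasicentral for $\E$. Then
\[
\phi(a)=\lim_j\Big(e_j^{1/2}\phi(a)e_j^{1/2}+(1-e_j)^{1/2}\sigma(a)(1-e_j)^{1/2}\Big).
\]
The first summand is a nuclear map of $a$, and the second is tame. This proves the claim.

It remains to descend from $\A_\omega$ to $\A$. Represent $(\phi(u_i))_i$ by tuples $W^{(k)}\in U(\A)^n$. Passing to a subsequence, we may assume that the following statements hold as $k\to\infty$.
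\begin{itemize}
\item[(i)] $\|\sum_gc_gW^{(k)}_g\|\to\|\sum_gc_g\lambda_g\|$ for all finitely supported scalar families $(c_g)$.
\item[(ii)] $\|W^{(k)}_i-\theta(u_i)\|_2\to0$ and $d(W^{(k)}_i)\to d(y_i)$.
\item[(iii)] For some fixed $m$, the unitary $W^{(k)}_iy_i^*\oplus1_{m-1}$ is within $o(1)$ of a product of $m$ elements $\exp(ih)$, with $h\in\Mat_m(\A)$ a self-adjoint contraction.
\item[(iv)] For every $S$ and $\epsilon$ there is $\delta$ such that \eqref{e:tame} holds with $s_k(g)=W^{(k)}_g$ for all large $k$.
\end{itemize}
Indeed, these amount to countably many conditions on $k$, each satisfied by $\omega$-most $k$. For (iii) we use $[\phi(u_i)]=[y_i]$ in $K_1(\A_\omega)$, and for (iv) we use Lemma \ref{l:tame}.

By (i)--(iv), any two further subsequences define $*$-homomorphisms $\A\to\A_\omega$ that satisfy the hypotheses of Lemma \ref{l:unique}. Consequently, for each $\epsilon>0$, the tuples $W^{(k)}$ and $W^{(l)}$ are unitarily conjugate up to $\epsilon$ once $k$ and $l$ are large. So there are $k_1<k_2<\cdots$ and $v_j\in U(\A)$ such that the limits
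\[
\beta(u_i)=\lim_jv_jW^{(k_j)}_iv_j^*
\]
exist in norm. By (i), they define a unital endomorphism $\beta$ of $\A$. By (ii), $\gamma_\beta=\gamma$ and $\bar\beta\approx_2\theta$.
\end{proof}

\subsection{The structure of the automorphism group}
By Lemma \ref{l:known}(5), $\Out(\M)$ is a Polish group in the quotient topology. Define
\[
\Psi:\Aut(\A)\to G_n\times\Out(\M),\qquad\Psi(\alpha)=(\gamma_\alpha,[\bar\alpha]).
\]

\begin{theorem}\label{t:main}
Let $2\le n<\infty$ and $\A=C^*_r(\F_n)$. Then
\begin{enumerate}
\item[(a)] $\Inn(\A)=\Inn_0(\A)$, and this group is topologically simple;
\item[(b)] the sequence
\[
\{1\}\to\Inn(\A)\to\Aut(\A)\xrightarrow{\Psi}\big(\T^n\rtimes GL_n(\Z)\big)\times\Out(L(\F_n))\to\{1\}
\]
is exact, and $\Psi$ induces an isomorphism of topological groups on $\Aut(\A)/\Inn(\A)$;
\item[(c)] every weakly dense $C^*$-subalgebra of $L(\F_n)$ that is isomorphic to $\A$ has the form $v\A v^*$ for a unitary $v\in L(\F_n)$.
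\end{enumerate}
\end{theorem}

\begin{proof}
(a) The group $U(\A)$ is generated by $U(\A)_0$ and $u_1,\dots,u_n$. So for the equality it is enough to show that $\Ad(u_j)\in\Inn_0(\A)$ for each $j$. Write $u_j=\exp(ia)$ with $a\in\M$ self-adjoint, and lift $a$ to a self-adjoint $\tilde a\in\A_\omega$. Then $v=u_j\exp(-i\tilde a)$ lies in $1+\J$, and $[v]=[u_j]$ in $K_1(\A_\omega)$.

Apply Lemma \ref{l:sep} to the inclusion $\iota$ with $X=\{v-1\}$, and then apply Theorem \ref{t:sections}(c). Passing to coordinates, we find for each $\epsilon>0$ a unitary $w\in\A$ with $[w]=[u_j]$ in $K_1(\A)$ and $\|wu_i-u_iw\|<\epsilon$ for all $i$. Then $u_jw^*\in U(\A)_0$, and $\Ad(u_jw^*)$ is within $\epsilon$ of $\Ad(u_j)$ on the generators. This proves the equality. Topological simplicity is Robert's theorem \cite{Rob}.

(b) By Lemma \ref{l:known}(5), an automorphism of $\M$ is inner exactly when it is $\approx_2$-equivalent to the identity. So the kernel of $\Psi$ is $\Inn(\A)$, by Theorem \ref{t:unique}.

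Let $\gamma\in G_n$ and $\theta\in\Aut(\M)$. Theorem \ref{t:exist} gives endomorphisms $\beta$ and $\beta'$ for $(\gamma,\theta)$ and $(\gamma^{-1},\theta^{-1})$ respectively. By Theorem \ref{t:unique}, both $\beta\circ\beta'$ and $\beta'\circ\beta$ are approximately unitarily equivalent to $\id_\A$. Elliott's intertwining argument \cite[Corollary 2.3.4]{Ror} now gives $\alpha\in\Aut(\A)$ that is approximately unitarily equivalent to $\beta$. Then $\gamma_\alpha=\gamma$ and $\bar\alpha\approx_2\theta$. Hence $\bar\alpha\circ\theta^{-1}$ is inner, and $\Psi(\alpha)=(\gamma,[\theta])$. Finally, $\Psi$ is a continuous surjective homomorphism of Polish groups, so it is open.

(c) By uniqueness of the trace, an isomorphism from $\A$ onto such a subalgebra extends to some $\theta\in\Aut(\M)$. By (b), $\theta=\Ad(v)\circ\bar\alpha$ for some $\alpha\in\Aut(\A)$ and $v\in U(\M)$. Thus $\theta(\A)=v\A v^*$.
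\end{proof}

\begin{remark}
Statement (2) of the introduction is the surjectivity of $\Psi$ onto $G_n\times\{1\}$. Theorem \ref{t:main} does not compute $\Out(L(\F_n))$. It shows that this group is a direct factor of $\Aut(\A)/\Inn(\A)$, and that the complementary factor is the one predicted by the nuclear theory. Our proof of Theorem \ref{t:small} is specific to free groups. We do not know whether part (a) of that theorem holds for all hyperbolic groups.
\end{remark}

\end{document}
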